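\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[authoryear,round]{natbib}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bX}{{\bf X}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bz}{{\bf z}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{tech}{Technical Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{center}
{\Large\textbf{\textsf{On the consistency of fully grown random forests with bootstrap}}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent In their usual form, random forests average CART trees grown on bootstrap samples until each leaf holds a fixed number of observations. This estimate is known to be inconsistent when there is one covariate. We prove that it is $\mathbb L^2$ consistent in every fixed dimension $d\ge2$, without subsampling, honesty or growing leaves. The result concerns forests that examine all coordinates at each node, as the regression forest of scikit-learn does by default. We assume a uniform design, Gaussian noise, and a H\"older regression function that is additive or, more generally, satisfies a weak impurity decrease condition. The proof shows that a branch of a CART tree forgets its past, and deduces that the prediction of a tree is noise sensitive.
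\end{abstract}

\section{Introduction}

The random forests of \citet{Br01}, like the bagged trees from which they derive \citep{Br96}, combine three ingredients. Each tree sees a bootstrap sample of size $n$. Its cuts are chosen by the CART criterion \citep{BFOS}, from the same responses that are later averaged in the leaves. Finally, it is grown until the leaves contain a fixed number of points. Such a tree overfits, and averaging is supposed to remove the noise it has fitted.

The available consistency theorems give up at least one of these ingredients. \citet{SBV15}, \citet{Chi22} and \citet{KT24} treat CART trees that are stopped early. \citet{WA18} allow small leaves, but use honest trees and subsamples of size $o(n)$. \citet{Sc16} shows that fully grown quantile trees, whose cuts ignore the responses, form a consistent forest under subsampling, and leaves the bootstrap case open. \citet{ABS23} dispense with subsampling for median trees, whose cuts also ignore the responses. For fully grown CART trees, the closest result is Theorem 2 of \citet{SBV15}. It needs subsamples of size $o(n/\log n)$ and a hypothesis on the dependence between the noise and the partition, which its authors could not verify. \citet{BP26} give a recent account of this gap.

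On the negative side, \citet{CSW26} prove that, with one covariate, the unmodified algorithm is inconsistent for every fixed node size. Work on nonadaptive forests suggests that higher dimensions may be different, since about $(\log n)^{d-1}$ observations can then share a leaf with a given point \citep{LJ06,BD10}. To our knowledge, it was not known whether greedy trees exploit this freedom, or whether choosing the leaves from the responses leaves a bias.

We show that the forest with all three ingredients is consistent for every $d\geq2$, in a setting that contains the additive model of \citet{SBV15} with H\"older components. The result is for $m_{\rm try}=d$, so the bootstrap is the only source of diversity among trees. The case $m_{\rm try}<d$ is not covered.

Section 2 sets the notation and Section 3 states the consistency results. Section 4 presents the property of a single tree on which they rest. The proofs are in Section 5.

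\section{Notation}

The sample $\mathcal D_n$ consists of $n$ independent copies $(\bX_i,Y_i)$ of a pair $(\bX,Y)\in[0,1]^d\times\mathbb R$, and $m(\bx)=\E[Y|\bX=\bx]$. A box $A$ is a product of intervals. We write $|A|$ for its volume, $\ell_a(A)$ for its side in direction $a$, and $\osc(A)$ for the oscillation of $m$ on $A$.

To grow a tree, we draw $n$ observations with replacement. Observation $i$ is drawn $w_i$ times, and $\Theta=(w_i)_i$. Let $N(A)$ be the total weight in $A$ and $\bar Y_A$ the weighted mean response. The node size $n_0\geq1$ is fixed. Starting from $[0,1]^d$, every cell $A$ with more than $n_0$ distinct resampled points is cut into $A_L$ and $A_R$ so as to maximize
\begin{equation}\label{crit}
\Big|\sum_{\bX_i\in A_L}w_i(Y_i-\bar Y_A)\Big|\,\Big(\frac1{N(A_L)}+\frac1{N(A_R)}\Big)^{1/2}.
\end{equation}
This is the square root of the decrease in the sum of squares. The maximum is over all $d$ directions and all midpoints between consecutive points of the cell, with ties going to the first direction. The tree estimate $m_n(\bx,\Theta)$ is $\bar Y_A$, where $A$ is the leaf containing $\bx$. The finite and infinite forests are
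\[
m_{M,n}(\bx)=\frac1M\sum_{j=1}^Mm_n(\bx,\Theta_j),\qquad m_{\infty,n}(\bx)=\E_\Theta[m_n(\bx,\Theta)],
\]
and the risk of an estimate $\hat m$ is $R(\hat m)=\E[\hat m(\bX)-m(\bX)]^2$. Throughout,
\[
L=\log n,\qquad K=\log\log n .
\]

\section{Consistency of fully grown forests}

\noindent{\bf (H1)} \emph{One has $Y=m(\bX)+\eps$, where $\bX$ is uniform on $[0,1]^d$ and $\eps\sim\mathcal N(0,\sigma^2)$ is independent of $\bX$, with $\sigma>0$.}

\medskip
A cut that divides a box $A$ in proportions $p$ and $1-p$ has gain $p(1-p)(\bar m_L-\bar m_R)^2$, where $\bar m_L$ and $\bar m_R$ are the means of $m$ on the two parts. Let $\Delta(A)$ be the largest gain in $A$.

\medskip
\noindent{\bf (H2)} \emph{The function $m$ is H\"older continuous with some exponent $\beta>0$, and there are $c,\gamma>0$ such that $\Delta(A)\ge c\osc(A)^\gamma$ for every box $A$.}

\medskip
Every additive H\"older function satisfies {\bf (H2)}, and any of its components may be constant. Indeed, if $o=\osc(A)$, one component differs from its mean by at least $o/(4d)$ on an interval of relative length $co^{1/\beta}$. Cutting at one of the two ends of this interval gives $\Delta(A)\ge c\,o^{2+2/\beta}$. Similarly, a H\"older function has variance at least $c\,o^{2+d/\beta}$ on $A$, so {\bf (H2)} holds for H\"older functions with the sufficient impurity decrease property of \citet{Chi22}.

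\begin{theorem}\label{main}
Let $d\ge2$ and $n_0\geq1$, and assume {\bf (H1)} and {\bf (H2)}. Then $R(m_{\infty,n})\to0$ as $n\to\infty$. Moreover, $R(m_{M,n})\to0$ whenever $M$ and $n$ both tend to infinity.
\end{theorem}

For $n_0=1$, these are the default regression trees of scikit-learn's forest, apart from tie-breaking. \citet[Theorem 2.1 and Corollary 1]{CSW26} show that the risk does not tend to zero when $d=1$, under assumptions weaker than ours. We obtain the following dichotomy.

\begin{corollary}
Under {\bf (H1)} and {\bf (H2)}, the infinite bootstrap forest with one observation per leaf is $\mathbb L^2$ consistent if and only if $d\ge2$.
\end{corollary}

The proof also applies to sampling without replacement.

\begin{theorem}\label{sub}
Theorem \ref{main} remains true if each tree is grown on $a_n$ observations drawn without replacement, where $a_n\to\infty$ and $\limsup a_n/n<1$.
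\end{theorem}

Thus, for $m_{\rm try}=d\geq2$ and H\"older components, Theorem 2 of \citet{SBV15} holds without its dependence hypothesis and without a vanishing subsampling rate. Our argument gives no useful rate of convergence, and it relies on the symmetry of the noise.

\section{Loss of memory along a branch}

Two things could make the forest fail. The cuts could favor leaves whose noise has a certain sign, decided higher up in the tree. Different trees could also select leaves of the same shape, and hence the same observations. The next theorem excludes both.

Let $Z(\bx)$ be the error $m_n(\bx,\Theta)-m(\bx)$, truncated to a fixed symmetric interval. To a box $A$ we associate the lattice point $(\lfloor-\log_2\ell_a(A)\rfloor)_{a\le d}$. The points associated with the successive cells containing $\bx$, joined by unit steps, form a monotone path in $\mathbb N^d$. We call it the \emph{trace} of $\bx$. The \emph{mass} of $\lambda\in\mathbb N^d$ is $n2^{-\sum_a\lambda_a}$, and distances in $\mathbb N^d$ are in the supremum norm.

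Let $J$ be a fixed positive multiple of $\sqrt L$. We write $\cO(\bx)$ for the resampled data lying outside
\[
\Big\{\bz:\ n\prod_a|z_a-x_a|\le e^{4J}\Big\},
\]
together with any independent randomization.

\begin{theorem}\label{forget}
Under the assumptions of Theorem \ref{main}:
\begin{enumerate}
\item[(a)] $\E[g_n(\bX,\cO(\bX))Z(\bX)]\to0$ for all uniformly bounded functions $g_n$;
\item[(b)] if $\lambda_n(\bX,\cO(\bX))$ is a lattice point of mass at most $e^{J/10^4}$, the probability that the trace of $\bX$ passes within $K^3$ of it tends to zero.
\end{enumerate}
\end{theorem}

To pass from Theorem \ref{forget} to Theorem \ref{main}, we view the bootstrap as a noise operator and show that $Z$ is noise sensitive in the sense of \citet{BKS}. We adapt the revealment inequality of \citet{SS10} for this purpose.

Theorem \ref{forget} rests on \emph{traps}. A trap is a weak signal that forces CART through a node determined exactly by the data in a small box, whatever happened before. When $d\ge2$, a trap can be added inside a cell without changing any earlier cut. Since the noise produces traps by itself often enough, they must behave like ordinary cells. But a trap can be given either sign and several shapes, so ordinary cells favor neither a sign nor a shape. This is a local modification argument, in the spirit of \citet{BK89}.

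The main obstacle to building traps is the end-cut preference of CART \citep{BFOS,CKT22}: between two large cuts, the tree removes a great many thin slices. We show that the final result of this erosion is stable. Technical Lemma \ref{runs}, which limits the erosion, is related to the existence of slow points of Brownian motion \citep{Ka85}.

\section{Proofs}

\subsection{Preliminaries}

We take $\sigma=1$. The letters $c,C$ denote positive constants that do not depend on $n$. An event is \emph{likely} if its probability tends to one, and \emph{overwhelming} if it fails with probability $O(n^{-p})$ for every $p$. Meshes of grids are rounded to powers of two. Technical Lemmas \ref{runs} and \ref{hull} are stated and proved at the end of the section.

The \emph{Poisson model of mass $\nu\leq n$} is a Poisson process of intensity $\nu$ on $[0,1]^d$, with independent marks $w\sim\text{Poisson}(1)$ and $\eps\sim\mathcal N(0,1)$. Points of weight zero are dropped. Let $\mu$ be its law for $\nu=n$. The bootstrap sample $\cS$ is obtained by conditioning on $n$ points before dropping and on total weight $n$, an event of probability at least $c/n$. Hence $\cS$ has a density $\varphi$ with respect to $\mu$, which does not involve the noise, and
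\begin{equation}\label{dens}
\varphi\le C\sqrt n\;\mathbf 1_{\sum w_i=n}.
\end{equation}
In particular, events that are overwhelming under $\mu$ are overwhelming for $\cS$.

The \emph{mass} of a box $B$ is $\nu|B|$, and $S(B)=\sum_{\bX_i\in B}w_i\eps_i$. By Bernstein's inequality and a union bound over a polynomial grid, it is overwhelming that all $w_i$ and $|\eps_i|$ are at most $L$ and that, for all boxes,
\begin{equation}\label{unif}
\big|N(B)-\nu|B|\big|+|S(B)|\le L^4\big(1+\sqrt{\nu|B|}\big).
\end{equation}
The sums of $1$, $w_i^2$ and $w_im(\bX_i)$ obey the same bound around their means. We include these bounds in (\ref{unif}), and assume it whenever convenient. If $B$ has mass at least $L^{10}$, L\'evy's inequality, applied one coordinate at a time, gives
\begin{equation}\label{tail}
\P\Big[\text{(\ref{unif}) holds and }\sup_{B'\subset B}|S(B')|\ge t\sqrt{\nu|B|}\Big]\le Ce^{-ct^2}.
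\end{equation}

Fix a direction and a family of cross-sections, that is, boxes in the other $d-1$ coordinates. A \emph{slice} is the product of an interval and one of these cross-sections. A \emph{run of level $\tau$} is a finite sequence of consecutive intervals, called \emph{pieces}, each carrying a slice with $|S|/\sqrt N\ge\tau$.

\begin{lemma}\label{mom}
One has $\sup_n\E[m_n(\bX,\Theta)^4]<\infty$.
\end{lemma}

\begin{proof}
Condition on the weights, and let $n'$ be the number of distinct resampled points. For $1\le s\le n'$, choose $j$ with $2^{-j}\le4^{-d}s/n'<2^{1-j}$. In each leaf of volume at least $s/n'$, choose a dyadic box with at least $4^{-d}$ of its volume.

These boxes are unions of cells of a single tree of depth $j$ whose cuts are all halvings. Indeed, if a dyadic cell contains several of them, the first CART cut that separates two of them gives a direction in which none spans the cell. We halve the cell in that direction. A cell that strictly contains just one box is treated likewise.

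The union $U$ of the boxes therefore takes at most $(2d)^{2^j}$ values, and it contains at most $n_02^j$ points. A fixed set of volume at least $u/n'$ has so few points with probability at most $\exp(n_02^j-u/2)$. Hence $\E|U|\le C/s$, and the leaf of $\bX$ has volume at least $s/n'$ with probability at most $C/s$. This is trivially true for $s>n'$ as well. The leaf thus contains a point with $|\eps_i|>t$ with probability at most $C/s+s\,\P[|\eps|>t]$. Take $s=e^{t^2/4}$.
\end{proof}

\begin{lemma}\label{shrink}
On the event (\ref{unif}), every $\bx$ lies in a cell $A$ of mass at least $\sqrt n$ with $\osc(A)\le n^{-c}$.
\end{lemma}

\begin{proof}
Let $o=n^{-c}$, with $c$ small. Suppose that $A$ has all sides at least $n^{-1/(2d)}$ and that $\osc(A)>o$. By (\ref{unif}), the criterion of every cut is within $L^C$ of the square root of $n|A|$ times its gain. By {\bf (H2)}, the cut made has gain at least $c'o^\gamma$. If it divides a side $\ell$ in proportions $p$ and $1-p$, its gain is at most $Cp(1-p)\ell^{2\beta}$. Both new sides are therefore at least $o^{C}\ge n^{-1/(2d)}$. We conclude by induction.
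\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{sub}}

We have $R(m_{M,n})=R(m_{\infty,n})+M^{-1}\E[\mathbb V_\Theta\, m_n(\bX,\Theta)]$ \citep[Theorem 3.3]{Sc16}. By Lemma \ref{mom}, it is thus enough to show that $F(\bx)=\E[Z(\bx)|\mathcal D_n]$ satisfies $\E|F(\bX)|\to0$ at each truncation level.

\paragraph{Step 1: the bootstrap as a noise operator.}
Let $r=9/10$. Let $\mathsf P$ be the Markov operator that keeps each point with probability $r$ and adds an independent Poisson sample of mass $(1-r)n$. It is reversible for $\mu$. The added points of weight one smooth the constraint in (\ref{dens}), so $\mathsf P\varphi\le C$.

Let $\cS_0$ be an independent Poisson sample of mass $(r^{-3}-1)n$. It has about $0.24n$ points, whereas about $0.37n$ observations are out of bag. With overwhelming probability, we can realize $\cS_0$ by giving artificial weights to out-of-bag observations. Then $\mathcal D_n$ is obtained from the superposition $\cS+\cS_0$ by forgetting the weights and adding independent points. Hence
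\[
\E|F(\bx)|\le\E\big|\E[Z(\bx)\,|\,\cS+\cS_0]\big|+o(1)\le\big\langle Z(\bx)\varphi,\mathsf P^3(Z(\bx)\varphi)\big\rangle_\mu^{1/2}+o(1).
\]
For the second inequality, note that the middle term is the $\mathbb L^1$ norm, under the Poisson law of mass $r^{-3}n$, of the mean of $Z(\bx)\varphi$ over $r^3$-thinnings. We have bounded it by the $\mathbb L^2$ norm.

The function $\Gamma(\bx,\cdot)=\mathsf P^2(Z(\bx)\varphi)$ is the image of a bounded function under $\mathsf P$. Let $\cS'$ be obtained by applying $\mathsf P$ to $\cS$. It has a bounded density with respect to $\mu$. We must prove that
\begin{equation}\label{goal}
\E[Z(\bX)\Gamma(\bX,\cS')]\to0 .
\end{equation}

\paragraph{Step 2: shells.}
The \emph{shell} $\lambda\in\mathbb N^d$ around $\bx$ is the set of $\bz$ with $2^{-\lambda_a-1}<|z_a-x_a|\le2^{-\lambda_a}$ for all $a$. Under $\mu$, the shells are independent. The operator $\mathsf P$ acts on each separately, and contracts centered functions by $r$ in $\mathbb L^2$ \citep[Mehler's formula; see][Chapter 20]{LP17}. In the Hoeffding decomposition of $\Gamma(\bx,\cdot)$ over the shells, the part of degree $j$ therefore has norm at most $Cr^j$.

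Call a shell \emph{outer} if $\lambda$ has mass above $e^{5J}$, and \emph{inner} if this mass lies in $[e^{-K^2},e^{J/10^4}]$. Fix an integer $i_0$. For $J=10^{5i}\sqrt L$ with $1\le i\le i_0$, the ranges between inner and outer shells are disjoint. For one of these values of $J$, averaging $\Gamma$ over the shells in that range changes it by at most $C/\sqrt{i_0}$ in $\mathbb L^2(d\bx\otimes\mu)$. The shells of mass below $e^{-K^2}$ are likely to be all empty, so we average over them too. At a cost of $C/\sqrt{i_0}+o(1)$ in (\ref{goal}), we may now assume that $\Gamma$ depends only on the outer part $\cO$ of $\cS'$ and on the $O(L^d)$ inner shells.

\paragraph{Step 3: shells far from the trace can be resampled.}
We start with an entropy bound. Suppose that a configuration $\cS$ has relative entropy at most $h$ with respect to $\mu$. Let $H_1,\dots,H_q$ be disjoint regions outside a box $A$. Then
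\begin{equation}\label{ent}
\sum_l\E\,\mathrm{KL}\big(\text{law of }\cS'\cap H_l\text{ given }\cS'\setminus H_l\text{ and }\cS\cap A\ \big\|\ \mu_{|H_l}\big)\le9h .
\end{equation}
Indeed, $\mathsf P$ splits a configuration into ten parts and redraws one. By Han's inequality \citep[Chapter 4]{BLM}, it multiplies relative entropy by at most $9/10$. Apply $\mathsf P$ in $H_1,\dots,H_q$ successively. Let $h_l$ be the conditional relative entropy of region $H_l$ given the rest, just before it is treated. Treating it lowers the total relative entropy by at least $h_l/10$, and leaves a conditional relative entropy of at most $9h_l/10$. By convexity, treating the other regions cannot increase the latter. This gives (\ref{ent}).

Round all cuts to multiples of $n^{-10}$. Outside an event of probability $O(1/n)$, this changes the routing of no point, moves the trace by a bounded amount, and the trace has length $O(L)$. For $j=O(L)$, let $A$ be the first cell of $\bX$ whose lattice point has coordinate sum at least $j$. The pair formed by $A$ and the trace up to $A$ takes at most $e^{CL}$ values. Given this pair, $\bX$ is uniform on $A$ and independent of $\cS$, whose relative entropy is on average at most $CL$. The rest of the trace and $Z(\bX)$ are functions of $\bX$, $A$ and $\cS\cap A$.

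Fix a direction $a$. Apply (\ref{ent}) to the slabs of width $2^{3-K^2}\ell_a(A)$ that cross the whole cube, with $A$ removed, using two staggered families of slabs. By Pinsker's inequality, resampling $\cS'$ from $\mu$ in
\[
\{\bz\notin A:\ |z_a-X_a|\le2^{1-K^2}\ell_a(A)\}
\]
changes the joint law of $\bX$, its trace, $Z(\bX)$ and $\cS'$ by at most $e^{-cK^2}$ in total variation. The same is true for any part of this region that is determined by $\bX$ and its trace.

Call an inner shell $\lambda$ \emph{far} if the trace reaches, by a step in some direction $b$, a point $\lambda'$ with $\lambda'_b\ge\lambda_b+2$ and $\lambda'_a\le\lambda_a-K^2$ for some $a\ne b$. Each far shell lies in one of the $O(L)$ regions above. Resampling all far shells thus changes the joint law by at most $e^{-cK^2}$.

Let $\mathcal N$ be the set of the other inner shells. Each $\lambda\in\mathcal N$ is within $CK^2$ of the trace. If the trace leaves the set $\{\lambda':\lambda'_a\le\lambda_a+1\text{ for all }a\}$, consider the exit point. If it does not, consider its last point, whose mass is at most $L^{10}$ by (\ref{unif}).

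Finally, we apply (\ref{ent}) with $A=\emptyset$ and slabs of width of order $n^{-1/(2d)}$. This shows that, given $(\bX,\cO)$, the inner shells of $\cS'$ have law $\mu$ up to an average error $n^{-c}$.

\paragraph{Step 4: revealment.}
We now follow \citet{SS10}. For fixed $(\bX,\cO)$, write $\Gamma=\sum_E\Gamma_E$ for the Hoeffding decomposition over the inner shells. The degrees above $j_0$ contribute at most $Cr^{j_0}$ to (\ref{goal}). The term $\Gamma_\emptyset$ contributes $o(1)$ by Theorem \ref{forget}(a).

For $1\le j\le j_0$, let $g=\sum_{|E|=j}\Gamma_E$, and let $\bar g$ be its average over the far shells. As $|g|\le L^{C}$, the errors of Step 3 are negligible for both $g$ and $g^2$. Thus $\E[Zg]=\E[Z\bar g]+o(1)$. When the shells in $\mathcal N$ are fixed, $g$ has mean $\bar g$, and its components of degree $j$ are the $\Gamma_E$ with $E\cap\mathcal N=\emptyset$. Computing $\E[g^2]$ before and after resampling the far shells gives
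\[
\E\sum_{|E|=j}\|\Gamma_E\|^2\ \ge\ \E[\bar g^2]+\E\sum_{|E|=j}\|\Gamma_E\|^2\mathbf 1_{E\cap\mathcal N=\emptyset}-o(1).
\]
Therefore
\[
\E[\bar g^2]\le Cj\;\E\max_\lambda\P[\lambda\in\mathcal N\,|\,\bX,\cO]+o(1),
\]
which tends to zero by Theorem \ref{forget}(b). Letting $j_0$ and $i_0$ tend to infinity proves (\ref{goal}) and Theorem \ref{main}.

For Theorem \ref{sub}, use unit weights and replace $n$ by $a_n$ in all statements about one tree. Their proofs are unchanged. In Step 1, take $r=1-1/q$, with $q$ so large that $(r^{-3}-1)a_n\le(n-a_n)/2$ for large $n$. The constant $9$ in (\ref{ent}) becomes $q-1$. \qed

\subsection{Proof of Theorem \ref{forget}}

\paragraph{Traps.}
Let $Q$ be a box of mass $\nu$, with $\log\nu$ of order $\sqrt L$. We use coordinates in which $Q=[0,1]^d$. Signals are measured in units of $\nu^{-1/2}$ and sums $S(B)$ in units of $\nu^{1/2}$. Put $\alpha=10^{-5}d^{-2}$ and $W=K^{10d\alpha}$.

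Let $A$ be a box with sides at most $CK^\alpha$ that contains $Q$ in its middle half. Let $A^\circ\subset A$ have its faces within $1/K$ of those of $A$. We define nested boxes
\[
A^\circ=B_{-2d}\supset\dots\supset B_0=Q\supset\dots\supset B_{6d+1}
\]
by moving one face at a time. The first $2d$ moves, in any order, bring the faces onto those of $Q$. Three \emph{rounds} follow, each moving the $2d$ faces inward by $1/10$ in a fixed order. The last move shifts one face by a further $1/10$.

A \emph{trap signal} is, up to an additive constant, equal to
\[
t_s=K^{0.4}\,W^{3(6d+1-s)}\in[K^{0.4},K^{0.41}]\quad\text{on }B_{s-1}\setminus B_s,
\]
to zero on $B_{6d+1}$, and to a constant of size at most $K^{0.41}$ on $A\setminus A^\circ$. We allow two perturbations. One is a combination of boundedly many indicators of boxes in the first piece $B_{-2d}\setminus B_{1-2d}$, of size $O(t_{2-2d})$. The other is any function bounded by $1/\nu$. The unperturbed signal on $Q$ is the \emph{reference signal}.

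The noise is \emph{tame} on $A$ if it satisfies (\ref{unif}) there and:
\begin{enumerate}
\item[(T1)] $|S(B)|\le K^\alpha\sqrt v\log(e+1/v)$ whenever $B\subset A$, $|B|\le v$ and $v\ge e^{-K^4}$;
\item[(T2)] if a run of level $K^{0.2}$, with cross-sections of volume at least $4^{-d}$, covers an interval of length $y\ge e^{-2K^3}$, then a piece of length at least $y/K^4$ meets that interval.
\end{enumerate}
By (\ref{tail}), Technical Lemma \ref{runs} and union bounds over dyadic boxes and intervals, tameness fails on a fixed box with probability at most $\exp(-K^\alpha)$.

\begin{lemma}\label{trap}
There is a set $\cT$ of marked configurations $\omega$ in $[0,1]^d$, likely under the Poisson model of mass $\nu$, and a box $B(\omega)$ within $o(1)$ of $B_{6d}$, with the following property. If the noise is tame on $A$ and its restriction $\omega$ to $Q$ lies in $\cT$, then $B(\omega)$ is a node of the tree grown from $A$ with any trap signal. The same holds for $A=Q$ with the reference signal.
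\end{lemma}

Here $\cT$ and $B(\cdot)$ depend only on $\nu$ and $n$. Lemma \ref{trap} is proved in Section \ref{sectrap}.

We apply the argument below to two models. One is the bootstrap model. The other is the \emph{reference model}: the Poisson model of a mass $\nu\in[e^{J/2},e^{2J}]$, with the reference signal as regression function. In the reference model, masses are computed with $\nu$ and $J$ is replaced by $J/1000$. In both models, every point lies in a cell of mass at least $e^{3J}$ on which the regression function oscillates by at most $e^{-20J}$. For the bootstrap model, this is Lemma \ref{shrink}.

\begin{lemma}\label{jump}
There is $D=K^C$ such that, for each $y\in[J/2,2J]$, the first cell of $\bX$ of mass at most $e^y$ is likely to have mass at least $e^{y-D}$.
\end{lemma}

\begin{proof}
Start from the first cell with oscillation at most $e^{-20J}$. Divide the branch into $O(L)$ epochs, each ending as soon as the volume has been at least halved. The cells that are cut during an epoch lie in a bounded dilate $V$ of a dyadic box, and have sides comparable to those of $V$.

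Fix $V$ of mass at least $e^y$, and a direction. Consider cross-sections comparable to that of $V$, and let $\tau=C_1\sqrt{\log K}$. A coordinate $x$ is \emph{safe at scale $u$} if
\begin{enumerate}
\item[(i)] every slice over $[x+L^{20}u,x+2L^{20}u]$ has $S/\sqrt N\ge10\tau$;
\item[(ii)] no run of level $\tau$ contained in $[x-2L^{10}u,\,x-u/(4L^{10})]$ covers $[x-u,x-u/2]$.
\end{enumerate}
We use the scales for which a slab of $V$ of width $u$ has mass $e^yL^{-100i}$, with $1\le i\le K^{C_2}$.

Event (i) has probability at least $K^{-C}$, by (\ref{tail}) and a Gaussian shift of norm $C\tau$. Event (ii) has probability at least $1/2$ for large $C_1$. Indeed, by Technical Lemma \ref{runs} it suffices to exclude pieces longer than $u/C$ that meet the interval, and (\ref{tail}) does so for the $O(K)$ dyadic lengths concerned. All these events involve disjoint regions. For large $C_2$, a point is therefore safe at no scale with probability at most $L^{-6}$.

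Safety depends only on the data within relative distance $L^{-70}$. By Hoeffding's inequality, it is overwhelming that, in every $V$, all but a fraction $L^{-5}$ of coordinates are safe at some scale. The same holds for the mirror image of the definition.

The point $\bX$ is uniform in the first cell of an epoch, and the smaller children removed during the epoch are disjoint. With probability $1-O(L^{-5})$, the following statements therefore hold.
\begin{itemize}
\item All coordinates of $\bX$ are safe on both sides.
\item The point $\bX$ starts at relative distance at least $L^{-5}$ from the faces.
\item No cut that leaves $\bX$ in the larger child comes closer to $\bX$ than $L^{-10}$ times the width removed.
\end{itemize}

Suppose that such cuts brought a face within $u/2$ of $\bX$, where $u$ is the safe scale for this face. The pieces meeting $[x-u,x-u/2]$ would lie in the interval of (ii). By (i), one of the two ends of the slab in (i) offers a criterion of at least $2\tau$ at each of these cuts. The signal and the centering in (\ref{crit}) contribute $o(1)$ at these scales. The pieces would thus form a run of level $\tau$, contrary to (ii).

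The faces therefore stay at distance at least $u/2$ until the last cut of the epoch. That cut leaves $\bX$ in a cell of mass at least $e^{y-D}$.
\end{proof}

\paragraph{Step 1: averages over cells are nearly constant.}
Let $\Phi(\bx)$ be $g_nZ(\bx)$, or the indicator that the trace passes within $K^3$ of $\lambda_n$. We allow $\lambda_n$ to have mass up to $e^{J/10}$, and treat up to $K^4+1$ such functions at once. Write $\bar\Phi(A)$ for the mean of $\Phi$ over a cell $A$.

Given the data, the values of $\bar\Phi$ along the branch of $\bX$ form a bounded martingale. Divide $[J,2J]$ into stretches of length $10D$. By orthogonality of increments and Doob's inequality, there is a deterministic $y\in[J,2J]$ with the following property. If $A^+$ is the first cell of $\bX$ of mass at most $e^y$, then
\begin{equation}\label{doob}
\P\big[|\bar\Phi(B)-\bar\Phi(A^+)|>L^{-0.1}\text{ for some cell }B\subset A^+\text{ of }\bX\text{ of mass at least }e^{y-10D}\big]\le L^{-0.2}.
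\end{equation}

\paragraph{Step 2: hosts.}
The \emph{host} $A$ is the first cell of $\bX$ that is the smaller child of a parent of mass at most $e^{y-2D}$. The point $\bX$ stays in the larger child while the volume is divided by $L$ with probability at most $1/L$. By Lemma \ref{jump}, it is thus likely that $A^+$ has mass at least $e^{y-D}$ and that $A$ has mass at least $e^{y-5D}$.

Let $U$ be a largest dyadic box in the middle half of $A$. A \emph{type} consists of a sign and one of two shapes. The first shape has sides $K^{-\alpha}\ell_a(U)$. The second is obtained from it by doubling side 1 and halving side 2. We tile space by boxes of the given shape, with an independent uniform offset, and keep the tiles $Q\subset U$.

For the plus sign, let $\omega$ be the noise configuration in $Q$. If $\omega\in\cT$, add the reference signal to the responses, grow the tree from $B(\omega)$, and let $\Phi_Q$ be the mean of the resulting $\Phi$ over $B(\omega)$. Otherwise let $\Phi_Q=0$. For the minus sign, subtract the reference signal and use $-\omega$ in place of $\omega$ in $\cT$ and $B$. Let $\mathcal L_U$ be the law of $\Phi_Q$ when $Q$ is a uniformly chosen tile, $\omega$ is a fresh Poisson sample, and the $\cO(\bx)$ are kept fixed.

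Call $U$ \emph{good} if, for each type:
\begin{itemize}
\item the noise is tame on a bounded dilate of $U$, large enough to contain $A$;
\item at least $90\%$ of the tiles satisfy the condition $\pm\omega\in\cT$;
\item the empirical distribution function of the $\Phi_Q$ is within $1/10$ of that of $\mathcal L_U$.
\end{itemize}
The box $U$ of the host is likely to be good. To see this, fix a dyadic box $V$ of mass at most $e^{2J}$ in the Poisson model, and condition on the data outside a large dilate of $V$. This fixes $\cO(\bx)$ on $V$. By Hoeffding's inequality, each $U\subset V$ is bad with probability at most $\exp(-K^{\alpha/2})$, and these events have finite range of dependence. There are at most $(CD)^d$ relevant shapes of $U$, each with at least $ce^{D}$ translates in $V$. By Hoeffding's inequality again, it is overwhelming that bad boxes cover only a fraction $o(1)$ of every $V$. Now cover $A^+$ by boundedly many such $V$ of comparable sides.

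\paragraph{Step 3: a trap can be hidden from the ancestors.}
Let $b$ be the direction of the cut that created $A$. Define $A^\circ$ by shrinking $A$ by a relative amount of order $K^{-2}$, with faces on a dyadic grid of comparable mesh. The sibling of $A$ is wider than $A$. It therefore contains a translate $A'$ of $A^\circ$ in direction $b$, on the same grid and with a similar margin.

Given a tile $Q$, choose a trap signal whose first move is in a direction other than $b$. This is where we need $d\ge2$. Using the additive constant and the perturbation of the first piece, we arrange that the signal vanishes outside $A^\circ$ and has zero integral on every hyperplane $\{x_b=u\}$. On $A'$ we put the opposite of its translate. All $d$ marginals of the resulting function vanish.

Evaluate this function at the data points and multiply by the sign of the type. On each of the two boxes, subtract the negligible constant that makes the weighted sum exactly zero. We obtain a vector $v$ with $\|v\|\le K^{0.42}$, in the original units. By (\ref{unif}), its weighted partial sums along any coordinate are at most $L^C$.

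Add $v$ to the noise. In the parent of $A$ and in its ancestors, this affects only the candidate cuts that divide the points of $A^\circ$ or of $A'$. It changes their sum in (\ref{crit}) by at most $L^C$. We claim that, for fixed $(A^\circ,A')$, the probability that these boxes arise and that such a change can alter one of these cuts is at most $e^{-cJ}$.

To prove the claim, enlarge the two boxes by half their margins. Follow the branch that contains them until they are separated, forbidding all cuts that divide the points of an enlarged box. When $(A^\circ,A')$ arises, this is the true branch. Now fix a direction and one of the boxes. Raise the noise in its left margin and lower it in its right margin, with zero weighted total. This leaves the restricted branch and its criteria unchanged, and adds the same amount to the sums of all candidates that divide the box. Given the orthogonal components of the noise, this amount is Gaussian with standard deviation at least $e^{cJ}$. For each sign, the smallest distance of these sums to a winning value thus lies in $[0,L^C]$ with probability at most $L^Ce^{-cJ}$. This proves the claim.

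\paragraph{Step 4: traps behave like ordinary cells.}
We show that it is likely that, for each type,
\begin{equation}\label{median}
\mathcal L_U\big([\bar\Phi(A^+)-2L^{-0.1},\ \bar\Phi(A^+)+2L^{-0.1}]\big)\ge0.6 .
\end{equation}
Fix the type and the offset. For a plan $\pi=(A^\circ,A',U,Q)$, let $E_\pi$ be the event that
\begin{itemize}
\item $\pi$ arises from a host that satisfies the mass bounds of Step 2 and has a good $U$;
\item $\pm\omega\in\cT$, and adding $v$ preserves the ancestors;
\item $|\Phi_Q-\bar\Phi(A^+)|>2L^{-0.1}$.
\end{itemize}

On $E_\pi$, add $v$. By Lemma \ref{trap}, $B(\pm\omega)$ becomes a node, and the mean of $\Phi$ on it is $\Phi_Q+O(e^{-cJ})$. The tree changes only inside the parent of $A$, and $\cO(\bx)$ is unchanged for $\bx\in A^+$. Hence $\bar\Phi(A^+)$ changes by $O(e^{-D})$. The new node therefore satisfies the inequality in (\ref{doob}).

In any configuration, a given point lies in such a node for at most $K^C$ plans. Moreover, $\sum_\pi|Q|\le L^{d+1}$. Since $\langle v,\eps\rangle\le C\sqrt K\|v\|$ except with probability $L^{-d-2}$, the Gaussian shift formula gives
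\[
\P[E_\pi]\le e^{K^{0.95}}\P[E_\pi+v]+L^{-d-2}.
\]
By (\ref{doob}),
\[
\sum_\pi|Q|\,\P[E_\pi]\le K^Ce^{K^{0.95}}L^{-0.2}+1/L\to0 .
\]
Together with Steps 2 and 3, this makes it likely that $80\%$ of the tiles have $|\Phi_Q-\bar\Phi(A^+)|\le2L^{-0.1}$. As $U$ is good, (\ref{median}) follows.

\paragraph{Step 5: conclusion.}
Replacing the regression function by a constant on $Q$ changes the law of the responses by $o(1)$ in total variation. We may do so in (\ref{median}) and still have a probability above $1/2$.

For (a), the two signs then give laws that are mirror images of each other. The interval in (\ref{median}) must therefore meet its own mirror image. Hence $\bar\Phi(A^+)\to0$ in probability, and $\E\Phi(\bX)=\E\bar\Phi(A^+)\to0$.

For (b), suppose first that $\lambda_n$ is deterministic. Let $\Phi_i$ be the indicator associated with $\lambda_n+i(1,-1,0,\dots,0)$, for $0\le i\le K^4$. Trees commute with rescalings of the coordinates. The law $\mathcal L_U$ for $\Phi_i$ and the second shape is thus the law for $\Phi_{i+1}$ and the first shape. By (\ref{median}), it is likely that $|\bar\Phi_i(A^+)-\bar\Phi_{i+1}(A^+)|\le4L^{-0.1}$ for all $i$. Since traces are monotone, $\sum_i\Phi_i\le CK^3$. It follows that $\bar\Phi_0(A^+)\le C/K+4K^4L^{-0.1}$. This proves (b) for deterministic points, in both models.

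Finally, let $\lambda_n$ depend on $(\bx,\cO(\bx))$ in the bootstrap model. By (\ref{median}) and Markov's inequality, $\bar\Phi(A^+)$ is likely to be at most $o(1)$ plus twice the mean of $\mathcal L_U$. Average this mean over the offset. Each $\bx\in U$ then has a uniform position in its tile, while $\lambda_n$ stays fixed. By the last assertion of Lemma \ref{trap}, the average is at most $C$ times the largest probability, in the reference model, that the trace passes within $K^3$ of a deterministic point of mass at most $e^{J/10^4}$. We have just shown that this probability tends to zero. \qed

\subsection{Proof of Lemma \ref{trap}}\label{sectrap}

Put $\delta_0=K^{-0.7}$, $\eta=e^{-K^3}$ and $\zeta=\eta/L^{10}$. We first state the stability result for one face, which is proved in Section \ref{secero}.

Consider a slab of $Q$ of width $\eta/L$, called a \emph{block}. Fix cross-sections $C_1\supset\dots\supset C_h$, with $h\le2d$, and thresholds $\Lambda_j\in[cK^{0.4},K]$. We assume that $C_h$ and all nonempty differences $C_j\setminus C_{j+1}$ have volume at least $c$.

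An \emph{erosion} of the block consists of an initial cut followed by phases $j=1,\dots,h$. At each step of phase $j$, an adversary chooses
\begin{itemize}
\item a cross-section with faces within $2\eta$ of those of $C_j$;
\item numbers $|b_i|\le L\nu^{-1/2}$ and $N_0\ge c\nu$;
\item a threshold within $L\sqrt\eta$ of $\Lambda_j$.
\end{itemize}
Each slice to the right of the last cut receives the score
\[
\Big|\sum w_i(\eps_i+b_i)\Big|\,\Big(\frac1N+\frac1{N_0-N}\Big)^{1/2}.
\]
Either the best slice has score at least the threshold and is cut off, or all scores are at most the threshold and the phase ends. The initial cut maximizes the partial sum of $w_i(\eps_i+b_i)$ over the block, for a choice made as in phase 1. We require the total width removed after the initial cut to be at most $L^{-4}$ times that of the block.

\begin{lemma}\label{erosion}
With probability at least $1-L^{-1/3}$, the block is \emph{stable}, in the following sense. All its erosions end with the same cut. Moreover, the maximum of the partial sums of the noise over $C_1$ exceeds, by at least $\sqrt{\eta/L^3}$, their values within $\eta/L^2$ of the ends of the block.
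\end{lemma}

\paragraph{Step 1: the signal dictates the large cuts.}
Let $u_s$ be the position of the $s$-th prescribed move, and let $I_s=[u_s-\delta_0,u_s+\delta_0]$. Suppose that the current cell is within $\delta_0$ of $B_{s-1}$. On this cell, the signal is the sum of three terms: a step of height $t_s$ at $u_s$, a function of size $O(t_s/W^3)$, and a function of size $O(K^{0.41})$ supported within $2\delta_0$ of the faces. By (\ref{unif}), for cuts that remove a width at least $K^{-10}$, we may replace weights and signal sums by their means.

The step contributes nothing to cuts in other directions. In its own direction, its contribution peaks at $u_s$, where it is at least $ct_s$. At distance $x$ from $u_s$, it is smaller by at least $t_s\min(x,1)/W$. The rest of the signal contributes at most $t_s/W^2$, with the same bound on its Lipschitz constant near $u_s$. By (T1), the noise contributes at most $W$, with increments at most $W\sqrt x\log(e/x)$ near $u_s$.

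The cut made is therefore of one of two kinds. Either it lies within $K^{-0.75}$ of $u_s$, or it removes a slice of width less than $K^{-10}$ with $|S|/\sqrt N\ge K^{0.3}$. By (T2), successive cuts of the second kind move a face by at most $K^{-6}$. By induction, the tree makes one large cut in each $I_s$, in the prescribed order, with only thin cuts in between.

\paragraph{Step 2: canonical cuts.}
We define boxes $B_s^*$ from $\omega$ alone, starting with $B_0^*=Q$. Let $G_s(u)$ be the criterion of the cut of $B_{s-1}^*$ at $u\in I_s$, with weights and signal sums replaced by their means, and with the absolute value replaced by the sign of the step. Let $q_s$ maximize $G_s$ on the $\zeta$-grid. To obtain $B^*_s$, move the face to $q_s$, rounded down to the $\eta$-grid. As in Step 1, $q_s$ is likely to be within $K^{-0.75}$ of $u_s$. Let $\cT$ be the event that this holds and that, for all $s\leq 6d$:
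\begin{enumerate}
\item[(i)] $G_s(q_s)-G_s(u)\ge\sqrt x/\log^3(1/x)$ for all other grid points $u\in I_s$, where $x=|u-q_s|$;
\item[(ii)] for dyadic $x\in[\zeta,K^{-10}]$, every slab of the $x$-grid within $K^6x$ of $q_s$ has all its box sums bounded by $K^{0.1}\sqrt x$;
\item[(iii)] if $s$ is in the third round, the block containing $q_s$ is stable for the cross-sections of $B^*_s,\dots,B^*_{6d}$ and the thresholds $G_{s+1}(q_{s+1}),\dots,G_{6d+1}(q_{6d+1})$, rounded to the $\eta$-grid.
\end{enumerate}
We check that $\cT$ is likely.

For (i), fix a dyadic $x$ and condition on the design. Use only the points whose other coordinates lie in $[0.45,0.55]$. Let $v_q$ be the shift that is constant on each of $(q-x,q]$ and $(q,q+x]$, with weighted totals $t$ and $-t$, where $t=C\sqrt x/\log^3(1/x)$. Adding $v_{q_s}$ leaves the earlier canonical cuts unchanged. It preserves $q_s$, and creates a margin $ct$ at all distances at least $x$.

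The map $\eps\mapsto\eps+v_{q_s}$ is thus injective, and its image has probability
\[
\E\exp\big(-\langle v_{q_s},\eps\rangle-\|v_{q_s}\|^2/2\big)\ge1-\E\max_q|\langle v_q,\eps\rangle|-Ct^2/x\ge1-C\log^{-5/2}(1/x).
\]
The errors sum to $o(1)$ over dyadic $x\le2\delta_0$.

For (ii), the slabs of width $x$ in $I_s$ are exchangeable given the earlier canonical cuts. Let $\mathcal M_t$ be the set of slab positions within $2K^6x$ of a point of the $x$-grid where $G_s\ge G_s(q_s)-t$. Take $t=K^5\sqrt x$. We may assume that all box sums in these slabs are at most $K^4\sqrt x$, an exchangeable event. Swapping two slabs then changes $G_s$ by at most $t$. Swap each position with a uniformly chosen one. For any property ``bad'' of the content of a slab, we obtain
\begin{equation}\label{swap}
\P[\text{some slab in }\mathcal M_t\text{ is bad}]\le\E\big[|\mathcal M_{3t}|\times\text{fraction of bad slabs}\big].
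\end{equation}

Now $G_s$ is a random walk plus a drift, divided by a concave function, and the drift is linear on each side of $u_s$. Points where $G_s$ is nearly maximal are therefore close to the concave majorant of the walk on one half of $I_s$. Apply Technical Lemma \ref{hull}, with a union bound over the $e^{CK^3}$ possible cross-sections. It gives $|\mathcal M_{3t}|\le K^C$, outside an event of probability $e^{-K^4}$. For the property in (ii), the expected fraction of bad slabs is at most $\exp(-cK^{0.2})$, by (\ref{tail}). This proves that (ii) is likely.

For (iii), we swap blocks only within each interval of the $\eta$-grid. We judge them with the cross-sections and thresholds that would result if $q_s$ fell in that interval. Such swaps do not change these parameters. Each interval contains about $L$ independent blocks, and there are $e^{CK^3}$ choices of interval and parameters. By Lemma \ref{erosion} and Hoeffding's inequality, the fraction of unstable blocks is at most $2L^{-1/3}$ for all these choices, outside an event of probability $\exp(-L^{1/4})$. The argument for (\ref{swap}) then bounds the failure probability of (iii) by $K^CL^{-1/3}$.

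\paragraph{Step 3: the true cuts converge to the canonical ones.}
Suppose that the faces of the true cell are within $\delta$ of those of $B^*_{s-1}$, with $\eta\leq\delta\le2\delta_0$. Compare the increments of the true criterion and of $G_s$ between $q_s$ and a grid point at distance $x$. By (T1), the noise sums over the slab between these points differ by at most $CK^\alpha\sqrt{\delta x}\log(1/(\delta x))$. The signal, centering and normalization add at most
\[
C\big(K^{0.41}\delta+K^\alpha\sqrt\delta\log(1/\delta)\big)x+C\delta K^\alpha\sqrt x\log(1/x).
\]
The total is at most $\delta^{1/3}\sqrt x\log(1/x)$, and rounding to the grid costs at most $K^4\sqrt\zeta$. By (i), the true large cut is not at a distance $x\ge K^{30}\zeta$ from $q_s$ for which $\delta^{1/3}\log^4(1/x)\le1/2$.

Suppose next that this cut is within $y\geq K^{30}\zeta$ of $q_s$. If later thin cuts took the face beyond distance $3y$, then (T2) would give a piece of width at least $y/K^4$ within $3y$ of $q_s$. This contradicts (ii). In the first round, the piece may extend outside $Q$, but that part contributes $o(1)$ to its score, by (T1) and the value of $y$ below.

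We apply these two observations in each round. In the first, $\delta=2\delta_0$, and the new faces stay within $3\exp(-K^{0.05})$ of the $q_s$. In the second, $\delta=4\exp(-K^{0.05})$, and the new faces stay within $3K^{30}\zeta$ of the $q_s$. The same is true in the third.

Throughout the third round, the true cell is therefore within $2\eta$ of the canonical box. The best criterion in the next window is within $L\sqrt\eta$ of the canonical threshold. By stability, $q_s$ is not within $\eta/L^2$ of the ends of its block, so the true cut falls in that block. This cut and the thin cuts that follow it at the same face form an erosion, whose phases end at the successive large cuts. The numbers $b_i$ absorb the signal, the centering and, for the initial cut, the variation of the normalization.

By (iii), each of the $2d$ erosions ends at a position determined by $\omega$. The cell in which the last large cut is made is thus a function $B(\omega)$ of $\omega$ alone. \qed

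\subsection{Proof of Lemma \ref{erosion}}\label{secero}

We multiply lengths across the block by $\nu$, return to unnormalized sums, and extend the Poisson process to the whole line. \emph{Layer $j$} is the set of points over $C_j$, and $S_j$ is the partial sum process of $w_i\eps_i$ on this layer. \emph{Fringe points} are those within $2\eta$ of the boundary of some $C_j$. We identify a cut with the last point it removes, and speak of a jump that lands at this point. Put
\[
\kappa=e^{-K^{1.5}},\qquad k_*=e^{K^{2.5}},\qquad\text{and, for a scale }k\ge k_*,\qquad k_i=2kK^{-10i}.
\]
Let $i_*=\lceil K^2\rceil$. The second assertion of the lemma fails with probability at most $CK/\sqrt L$, by (\ref{tail}) and the reflection principle. We prove the first.

A \emph{query} from $p$ in layer $j$ maximizes
\[
s_j(p,q)=\frac{|S_j(q)-S_j(p)|}{\sqrt{|C_j|(q-p)}}
\]
over the points $q$ of the layer with $q-p\in[k_{i_*},2k]$. If the maximum exceeds $\Lambda_j$, we jump to the maximizer. Otherwise we pass to the next layer. A \emph{trial at scale $k$} from $(j,p)$ repeats this until the layers are exhausted, with a cap of $L$ queries.

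A \emph{vertex} of an interval $U$ is a point of some layer $j$ that is a vertex of the convex hull of the points $(q,S_j(q))$, as $q$ ranges over this layer in $U$. By Technical Lemma \ref{hull} and (\ref{unif}), it is overwhelming that every interval has at most $L^C$ vertices. In Steps 1 and 2, $U$ is a fixed interval of the $k_1$-grid.

\paragraph{Step 1: there is a gap among the lengths of the jumps.}
A \emph{chain} is a sequence of consecutive jumps that starts at a vertex of $U$, and is either a trial or a part of an erosion with jumps at most $k$. Chains are runs of level $cK^{0.4}$. \emph{Band $i$} is the range of lengths $(k_{i+1},k_i]$. We claim that, with probability $1-\exp(-cK^{1.1})$,
\begin{equation}\label{gap}
\begin{gathered}
\text{at most $K^{0.3}$ bands $i\le i_*$ contain a jump of some chain,}\\
\text{and no trial reaches the cap.}
\end{gathered}
\end{equation}

An interval of the $k_i$-grid is \emph{prominent} for a longer interval $I$ if, at one of its ends, some $S_j$ sampled on that grid is within $K^3\sqrt{k_i}$ of its concave majorant or convex minorant over $I$. It is also declared prominent for any interval that it contains. Outside an event of probability $e^{-K^2}$, the following hold within $L^2k$ of $U$, for all $i\le i_*+2$.
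\begin{itemize}
\item Each $S_j$ oscillates by at most $K^2\sqrt{k_i}$ on intervals of length $k_i$, by (\ref{tail}).
\item Runs with pieces at most $k_i$ are shorter than $K^4k_i$, by Technical Lemma \ref{runs}.
\item Each interval has at most $K^C$ prominent $k_i$-intervals, by Technical Lemma \ref{hull}.
\end{itemize}

Consider a jump of a chain in band $i'$. Near its landing point, $\pm S_j$ lies below a concave square-root curve, and touches it at the landing point. For an erosion, this holds up to $L^C(1+\sqrt{\eta k})\le\sqrt{k_{i_*}}$, by (\ref{unif}). For all $i>i'$, the jump therefore lands in a $k_i$-interval that is prominent for an interval of the $k_{i'+2}$-grid.

We define regions $\cU_i$ and active bands recursively. Take the $k_i$-intervals that are prominent for $U$, or for a $k_{i'+2}$-interval of $\cU_{i'}$ with $i'<i$ active. Let $\cU_i$ be their $2K^4k_i$-neighborhood, intersected with $\cU_{i-1}$ if $i\geq1$. Band $i$ is \emph{active} if some $S_j$ varies by at least $c'K^{0.4}\sqrt\ell$ over an interval in $\cU_i$ of length $\ell\in[k_{i+1}/2,2k_i]$ with ends on the $k_{i+2}$-grid.

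By induction, every jump of length at most $k_i$ of every chain lies in $\cU_i$. Indeed, it belongs to a run of such jumps that starts at the vertex or at the landing point of a longer jump. In particular, a band that contains a jump is active. If $a$ of the earlier bands are active, the recursion also gives $|\cU_i|\le K^{C(a+1)}k_i$.

Let $\mathcal F_i$ be generated by the design and by the values of all $S_j$ on the $k_i$-grid. The activity of band $i$ is $\mathcal F_{i+2}$-measurable, and the region $\cU_{i-2}\supset\cU_i$ is $\mathcal F_{i-1}$-measurable. Given $\mathcal F_{i-1}$, the increments in question are Gaussian with variance $O(\ell)$. Their means are $o(\sqrt\ell)$ as long as the grid increments obey the bound above. While at most $K^{0.3}$ bands have been found active, band $i$ is thus active with conditional probability at most
\[
K^{CK^{0.3}}e^{-cK^{0.8}}\le e^{-c'K^{0.8}}.
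\]
Among the first $K^{0.3}$ active bands, a third lie in one residue class modulo 3. A union bound over their positions proves the first part of (\ref{gap}). The number of jumps in a trial is then at most $K^{CK^{0.3}}<L/2$, which proves the second.

\paragraph{Step 2: the queries have margins.}
We claim that, with probability $1-L^C\kappa$, every query of every trial from a vertex of $U$ has the following property. Its maximum differs from $\Lambda_j$ by at least $\kappa$, and, if it jumps to $q$, then every other candidate $q'$ satisfies
\begin{equation}\label{margin}
s_j(p,q)-s_j(p,q')\ge\kappa\min\Big(1,\sqrt{\tfrac{1+|q-q'|}{q-p}}\Big).
\end{equation}

For an open interval $I$, the \emph{virtual} procedure is the same procedure with the points of $I$ forbidden as vertices and as candidates. The \emph{level} $\Lambda$ of a query is the larger of its maximum and its threshold. A virtual query \emph{exposes} $I$ if $I$ contains an end of its range, or if the left end $u$ of $I$ is in this range and
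\[
|S_j(u)-S_j(p)|\ge\Lambda\sqrt{|C_j|(u-p)}-L^{10}\sqrt{1+|I|}.
\]
If a real query agrees with the virtual procedure so far and has its best candidate in $I$, then the virtual query exposes $I$, by (\ref{unif}).

Take a family of intervals with bounded overlap, for which the numbers $1+|I|$ agree up to a factor $L^C$. It is overwhelming that
\begin{equation}\label{expo}
\text{there are at most $L^C$ pairs formed by an interval and a virtual query exposing it.}
\end{equation}
Indeed, at most $L^C$ intervals contain a real vertex or landing point, and each has at most $L^C$ virtual queries. For the other intervals, the virtual and real queries have the same origins and levels. Exposed intervals are then close to a concave majorant of $\pm S_j$, and Technical Lemma \ref{hull} counts them.

Now condition on the design, and fix a layer $j$ and a dyadic integer $b$. Divide the layer into groups of $b$ consecutive points. For a group, let $I$ run from the $b$-th point before it to the $b$-th point after it. Raise the noise at the $b$ points ending with the first point of the group, and lower it at the $b$ points following the group, with equal weighted totals. This adds a constant to $S_j$ on the group, and leaves $S_1,\dots,S_j$ unchanged outside $I$.

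Given the orthogonal components of the noise, the virtual queries in layers up to $j$ are fixed. The added constant is Gaussian with standard deviation at least $\sqrt b/L^C$. Consider such a query in layer $j$, with origin to the left of $I$ and at distance $\ell$ from the group. The best score in the group falls within $L^C\kappa\sqrt{b/\ell}$ of the virtual maximum, or of the threshold, with conditional probability at most $L^{C'}\kappa$. We sum over the pairs in (\ref{expo}), and over $j$ and $b$.

To deduce (\ref{margin}), take the largest $b$ for which the interval $I$ of the group of $q$ excludes both $p$ and $q'$. For the threshold, exclude only $p$. The same argument gives the maximum of $S_1$ over the block a margin $\kappa\sqrt{1+|q-q'|}$.

\paragraph{Step 3: exceptional places are not visited.}
Call $U$ \emph{bad at scale $k$} if the claim of Step 1 or Step 2 fails. We also call an interval of length $k_*$ bad if, within $L^2k_*$ of it, one of the following occurs:
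\begin{itemize}
\item there is a fringe point;
\item two slices of a layer with the same left end have values of $|S|/\sqrt N$ within $k_*^{-20}$ of each other;
\item one such value is within $k_*^{-20}$ of the threshold.
\end{itemize}
A union bound shows that this has probability at most $1/k_*$. In all cases, badness has probability at most $\exp(-cK^{1.1})$ and depends only on the data within $L^2k$.

We define a \emph{search} from the data alone. Its state starts as $(1,p)$, where $p$ maximizes $S_1$ over the block. The scale $k$ starts at $L^{-4}$ times the width of the block and is halved down to $k_*$. At each scale, we run the trial from the current state. If it has a jump longer than $k/2$, the new state is the layer and the landing point of the last such jump. The search makes at most $L^2$ queries, so (\ref{expo}) applies to it as well, with the initial maximization counted as a query.

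Cover the line by two staggered grids of intervals $I$ of length $L^{50}k$. The first landing in $I$ comes from a query that exposes $I$. Exposure depends only on the data outside $I$ and on the noise totals over $I$ in the sets $C_j\setminus C_{j+1}$ and $C_h$.

These totals are nearly independent of the data in a zone of length $3L^2k$ inside $I$. More precisely, condition on this zone and on the design, both obeying (\ref{unif}). The totals are then Gaussian. Their means are $O(L^{-19}\sqrt{|I|})$, and their variances are within a factor $1+O(L^{-40})$ of their nominal values. On the range allowed by (\ref{unif}), their density is thus within a constant factor of a fixed Gaussian density. Up to negligible terms, for $U$ in the middle half of $I$,
\[
\P[I\text{ is exposed and }U\text{ is bad}]\le C\,\P[I\text{ is exposed}]\;\P[U\text{ is bad}].
\]
We sum over $U$, $I$ and $k$, using (\ref{expo}). With probability $1-L^C\exp(-cK^{1.1})$, no landing point of the search lies in a bad interval of any scale.

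\paragraph{Step 4: every erosion follows the search.}
Let $q$ be a landing point of the search. There is no fringe point near $q$. Consider an interval of length $x$ that has $q$ as an end, or that satisfies $x\ge\sqrt{k_*}$. By (\ref{unif}), for every choice of the adversary in phase $j$,
\begin{equation}\label{pert}
\Big|\sum w_i(\eps_i+b_i)-\text{increment of }S_j\Big|\le\kappa^2\sqrt{1+x},\qquad\big|N-|C_j|x\big|\le L^C\sqrt{1+x}+\kappa^2x .
\end{equation}
With the margin of Step 2, this shows that every erosion starts at the maximizer of $S_1$.

We show by induction that the state of the search at scale $k$ gives the phase and the landing point of the erosion's last jump longer than $k$, or its initial cut if there is no such jump. Suppose this holds at scale $k$. The landing point is a vertex of its $k_1$-interval, so the trial and the rest of the erosion are both chains.

By (\ref{gap}), there is $\ell_0\in[4k_{i_*},k/4]$ such that no chain has a jump in a range of $cK^{1.7}$ bands just below $\ell_0$. Call jumps longer than $\ell_0$ \emph{long}. Between two long jumps, a chain moves by at most $\ell_0e^{-K^{1.6}}$.

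Suppose that the erosion and the trial have made the same long jumps so far, and are in the same layer. By (\ref{unif}) and (\ref{pert}), their scores for a candidate at distance at least $\ell_0/2$ differ by at most $\kappa^{3/2}$. If the trial jumps to $q$, the left side of (\ref{margin}) is changed by at most $\kappa^{1/2}$ times the right side. There are two cases.
\begin{itemize}
\item The trial leaves the layer without a further long jump. Then its last query shows that the erosion cannot make one in this phase.
\item The next long jump of the trial is in this layer and lands at $q$. Then the erosion cannot end the phase without a long jump, and its first long jump lands at $q$.
\end{itemize}
The two chains therefore have the same long jumps, which completes the induction.

At scale $k_*$, the rest of the erosion has length less than $L^2k_*$, by Technical Lemma \ref{runs}. This zone has no fringe point and no near tie, and the adversary changes scores and thresholds by much less than $k_*^{-20}$. All the remaining cuts, including the midpoints at which they are placed, are thus determined by the data. \qed

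\subsection{Proofs of Technical Lemmas \ref{runs} and \ref{hull}}

\begin{tech}\label{runs}
In the Poisson model, consider the cross-sections that lie in a fixed one and have at least a fraction $\theta$ of its volume. Let $\tau\ge C/\theta$, let $I$ be an interval, and let $r\geq1$ be an integer. With probability at least $1-2^{-r}$, every run of level $\tau$ that covers $I$ has a piece of length at least $|I|/r$ that meets $I$.
\end{tech}

\begin{proof}
For an interval $I'$, consider the event that some slice with $|S|/\sqrt N\ge\tau$ has width in $[|I'|,2|I'|)$ and meets $I'$. Its probability is at most some $p$, which can be made arbitrarily small, uniformly in $I'$, by the choice of $C$. If the surrounding slab has mass at least $C_1/\theta^2$, with $C_1$ large, this follows from the $\mathbb L^2$ maximal inequality for $S$ and for the centered $N$. Otherwise it follows from $S^2/N\le\sum w_i\eps_i^2$ and Markov's inequality.

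Given a run, consider the maximal dyadic subintervals of $I$ that meet a piece at least as long as themselves. They partition $I$, and are the leaves of a binary tree. If there are at most $r$ leaves, we are done.

Suppose there are $j>r$ leaves. By maximality, each meets a piece of less than twice its length, and a piece serves at most four leaves. At least $j/4$ of the above events thus occur on disjoint intervals, in order from left to right. For a given tree and a given set of leaves, this has probability at most $p^{j/4}$, by the strong Markov property at the earliest successive completions of the events. There are at most $8^j$ choices. Finally, $\sum_{j>r}(8p^{1/4})^j\le2^{-r}$ for small $p$.
\end{proof}

\begin{tech}\label{hull}
Let $S$ be a random walk with $q\geq2$ steps, whose increments are symmetric with bounded variance and satisfy $\P[S_i\ge c\sqrt i]\ge c$ for all $i$. Let $a\ge1$ and $x\ge\log q$. With probability at least $1-e^{-x}$, on every interval, at most $Ca^2x^2$ indices are within $a$ of the least concave majorant of $S$ on that interval.
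\end{tech}

\begin{proof}
For continuous increments, the number of faces of the majorant over $i$ steps is distributed as the number of cycles of a uniform permutation of $i$ elements \citep{SA54}. Ties can only reduce it. With probability $1-e^{-x}/3$, all the majorants therefore have at most $Cx$ faces. With the same probability, all slopes are at most $e^{Cx}$ in absolute value. Rounding them to multiples of $1/q$ leaves $e^{Cx}$ possible values.

Fix one such slope and a starting index. After reversing time if necessary, the walk minus the line has nonnegative drift. Each time it is at least $-a-2$ relative to its starting value, it has probability at least $c$ of exceeding $a+2$ within the next $Ca^2$ steps. The probability that it makes $C'a^2x$ such visits without exceeding $a+2$ is at most $e^{-c'C'x}$. By a union bound over slopes and starting indices, at most $C'a^2x$ indices are within $a$ of any one face.
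\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Arnould et al.(2023)]{ABS23} L.~Arnould, C.~Boyer and E.~Scornet. Is interpolation benign for random forest regression? In \emph{AISTATS}, 2023. arXiv:2202.03688.

\bibitem[Benjamini et al.(1999)]{BKS} I.~Benjamini, G.~Kalai and O.~Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES}, 90:5--43, 1999.

\bibitem[Bettinger and Portier(2026)]{BP26} J.~Bettinger and F.~Portier. A new look at forests: the double bootstrap random forest. arXiv:2612.09941, 2026.

\bibitem[Biau and Devroye(2010)]{BD10} G.~Biau and L.~Devroye. On the layered nearest neighbour estimate, the bagged nearest neighbour estimate and the random forest method in regression and classification. \emph{J. Multivariate Anal.}, 101:2499--2518, 2010.

\bibitem[Boucheron et al.(2013)]{BLM} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

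\bibitem[Breiman(1996)]{Br96} L.~Breiman. Bagging predictors. \emph{Machine Learning}, 24:123--140, 1996.

\bibitem[Breiman(2001)]{Br01} L.~Breiman. Random forests. \emph{Machine Learning}, 45:5--32, 2001.

\bibitem[Breiman et al.(1984)]{BFOS} L.~Breiman, J.~Friedman, R.~Olshen and C.~Stone. \emph{Classification and Regression Trees}. Wadsworth, 1984.

\bibitem[Burton and Keane(1989)]{BK89} R.~Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.}, 121:501--505, 1989.

\bibitem[Cattaneo et al.(2022)]{CKT22} M.~Cattaneo, J.~Klusowski and P.~Tian. On the pointwise behavior of recursive partitioning and its implications for heterogeneous causal effect estimation. arXiv:2211.10805, 2022.

\bibitem[Chetverikov et al.(2026)]{CSW26} D.~Chetverikov, A.~Shaikh and D.~Wilhelm. Inconsistency of deep random forests. arXiv:2612.06569, 2026.

\bibitem[Chi et al.(2022)]{Chi22} C.-M.~Chi, P.~Vossler, Y.~Fan and J.~Lv. Asymptotic properties of high-dimensional random forests. \emph{Ann. Statist.}, 50:3415--3438, 2022.

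\bibitem[Kahane(1985)]{Ka85} J.-P.~Kahane. \emph{Some Random Series of Functions}, 2nd edition. Cambridge University Press, 1985.

\bibitem[Klusowski and Tian(2024)]{KT24} J.~Klusowski and P.~Tian. Large scale prediction with decision trees. \emph{J. Amer. Statist. Assoc.}, 119:525--537, 2024.

\bibitem[Last and Penrose(2017)]{LP17} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem[Lin and Jeon(2006)]{LJ06} Y.~Lin and Y.~Jeon. Random forests and adaptive nearest neighbors. \emph{J. Amer. Statist. Assoc.}, 101:578--590, 2006.

\bibitem[Schramm and Steif(2010)]{SS10} O.~Schramm and J.~Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.}, 171:619--672, 2010.

\bibitem[Scornet(2016)]{Sc16} E.~Scornet. On the asymptotics of random forests. \emph{J. Multivariate Anal.}, 146:72--83, 2016. arXiv:1409.2090.

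\bibitem[Scornet et al.(2015)]{SBV15} E.~Scornet, G.~Biau and J.-P.~Vert. Consistency of random forests. \emph{Ann. Statist.}, 43:1716--1741, 2015.

\bibitem[Sparre Andersen(1954)]{SA54} E.~Sparre Andersen. On the fluctuations of sums of random variables II. \emph{Math. Scand.}, 2:195--223, 1954.

\bibitem[Wager and Athey(2018)]{WA18} S.~Wager and S.~Athey. Estimation and inference of heterogeneous treatment effects using random forests. \emph{J. Amer. Statist. Assoc.}, 113:1228--1242, 2018.

\end{thebibliography}

\end{document}
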